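\documentclass[reqno,10pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assumption}{Assumption}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sph}{\mathbb S^{d-1}}
\newcommand{\dd}{\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\dist}{\mathsf d}
\newcommand{\Acal}{\mathcal A}
\newcommand{\Ccal}{\mathcal C}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Gcal}{\mathcal G}
\newcommand{\Hcal}{\mathcal H}
\newcommand{\Pcal}{\mathcal P}
\newcommand{\Zcal}{\mathcal Z}
\newcommand{\Max}{\mathsf M}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\eps}{\varepsilon}

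\title{Large deviations for mass action jump processes\\ with a continuum of species: the Kac model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the full sample-path large-deviation principle (LDP) for Kac's collision process. This is the mass action system whose species are the velocities in $\RR^d$ and whose fluid limit is the homogeneous Boltzmann equation. The result covers hard spheres and cutoff hard potentials, and arbitrary deterministic initial conditions with converging empirical measure and energy, even those at which all limiting jump rates vanish. The lower bound, previously available for restricted classes of paths, is established for every path, including those that gain or lose energy. In particular, the rate function proposed by Basile, Benedetto, Bertini and Caglioti is the correct one. We also show that our growth condition on the rates is optimal.
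\end{abstract}
\maketitle

\section{Introduction}

\subsection{Large deviations of mass action jump processes}

Fix $d\ge2$. We consider $N$ particles whose velocities $V^N=(V_1,\dots,V_N)\in(\RR^d)^N$ form a Markov jump process with generator
\begin{equation}\label{e:gen}
(\mathcal L^NF)(V)=\frac1{2N}\sum_{i\ne j}\int_{\Sph}B(V_i-V_j,\omega)\big[F(\Gamma^{ij}_\omega V)-F(V)\big]\,\dd\omega .
\end{equation}
Here $\dd\omega$ is the uniform probability measure on the sphere, and $\Gamma^{ij}_\omega$ applies to $(V_i,V_j)$ the elastic collision
\[
\Gamma_\omega(v,v_*)=(v',v_*'):=\big(v-((v-v_*)\cdot\omega)\,\omega,\ v_*+((v-v_*)\cdot\omega)\,\omega\big).
\]
The main example is the hard sphere kernel $B(z,\omega)=|z\cdot\omega|$. This process, which goes back to Kac \cite{Kac}, is a reaction network with mass action kinetics: each velocity is a species and the reactions are $v+v_*\to v'+v_*'$. The concentrations form the empirical measure $\mu^N_t=N^{-1}\sum_i\delta_{V_i(t)}$, and the fluid limit is the Boltzmann equation
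\begin{equation}\label{e:boltz}
\frac{\dd}{\dd t}\int\varphi\,\dd\mu_t=\frac12\iiint\overline\nabla\varphi\;B(v-v_*,\omega)\,\dd\omega\,\mu_t(\dd v)\mu_t(\dd v_*),
\end{equation}
where $\overline\nabla\varphi:=\varphi(v')+\varphi(v_*')-\varphi(v)-\varphi(v_*)$.

In the large-deviation theory of mass action systems the delicate part is the lower bound, because a rate vanishes as soon as one of its reactants is absent. For finitely many species, Agazzi, Andreis, Patterson and Renger \cite{AAPR} prove the LDP from deterministic initial conditions under an escape assumption. They move the given path into a region where all rates are bounded from below, and they bound the cost of getting there. With a continuum of species no such region exists, since every probability measure gives arbitrarily small concentrations to most velocities. In addition, energy can be carried by $o(N)$ particles, which the limit of $\mu^N$ does not see.

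\begin{example}\label{ex:cold}
Take hard spheres, and let all particles but one be at rest. Then $\mu^N_0\to\delta_0$, a state at which all limiting rates vanish. If the exceptional particle has bounded speed, conservation of energy keeps $\mu^N_t$ near $\delta_0$ forever. Suppose instead that it has energy $eN$ with $e>0$. The total collision rate is then $O(\sqrt N)$, so staying at $\delta_0$ costs nothing on the exponential scale $N$. Yet the typical behaviour is different: by the production of moments \cite{Norris}, the energy $e$ is spread through the gas at every positive time. Thus the LDP must depend on more than the limit of $\mu^N_0$.
\end{example}

We show that the only further information needed is the limiting energy $e$. The LDP holds with the usual entropy of the reaction flux as rate function, on all paths that conserve momentum and whose energy never exceeds $e$. No regularity or escape condition is imposed on the path or on the initial state.

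\subsection{Literature and approach}

L\'eonard \cite{Leonard} proved a large-deviation upper bound for Boltzmann-type particle systems in 1995. Related rate functions appear in \cite{Rez,Bouchet,BGSS} for models with spatial structure, in \cite{BBBO} for Kac-like walks, and in \cite{PR} for the fluxes of finite reaction networks.

The closest works are \cite{Hey} and \cite{BBBC}. Heydecker \cite{Hey} proved an upper bound for Kac's process, and a matching lower bound for paths whose flux has a finite second moment. Such paths conserve energy. He also showed that the expected rate function is wrong in general: the solutions of \eqref{e:boltz} with increasing energy found by Lu and Wennberg \cite{LW} are rarer than it predicts. Basile, Benedetto, Bertini and Caglioti \cite{BBBC} proposed a corrected rate function for hard spheres with microcanonical and canonical initial data. They proved the upper bound, and the lower bound for fluxes with finite second moment and for a class of Lu--Wennberg solutions. To our knowledge, the lower bound for general paths has remained open for every choice of initial data.

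The usual proof tilts the dynamics and then needs uniqueness for a tilted Boltzmann equation, which forces a restriction on the path. We follow instead the idea of \cite{AAPR} of bounding directly the probability of an explicit set of jump sequences. The proof rests on three facts.
\begin{enumerate}[1.]
\item On a path of finite cost, the collisions with speed or tilt above $R$, or with kernel below $1/R$, have total mass $o(1/\log R)$. We can therefore afford a probability $R^{-C}$ for each of them. This takes the place of the integrability of the logarithm of the rates in \cite{AAPR}.
\item Any $m$ velocities can be turned into any other $m$ velocities with the same momentum and energy by at most $4m$ collisions. So we may omit the exceptional collisions and repair the resulting discrepancy. A small reservoir of particles holds the energy that is not visible in the path.
\item The map $\Gamma_\omega$ is a linear isometry. If collision partners are chosen according to a prescribed schedule, discretisation errors add up but are never amplified. A resolution polynomial in $R$ thus suffices, and each repair collision costs only $O(\log R)$.
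\end{enumerate}
The quadratic comparison in the third step is in the spirit of Tanaka's coupling \cite{Tanaka}, and the second step is an analogue of elimination by Givens rotations. We do not treat soft potentials, kernels without cutoff, or spatial transport.

\subsection{Outline}
Section~\ref{s:results} contains the notation, the assumptions and the main result, Theorem~\ref{t:main}, with two corollaries. The lower bound is proved in Section~\ref{s:lower} and the upper bound in Section~\ref{s:upper}. Section~\ref{s:random} proves the corollaries. Section~\ref{s:opt} shows that the growth condition is optimal, and Section~\ref{s:symbols} lists the main symbols.

\section{Notation and results}\label{s:results}

Fix $T>0$. Let $\Pcal$ be the set of probability measures on $\RR^d$, and let $\mathcal M$ be the set of finite nonnegative measures on
\[
\Zcal:=[0,T]\times\RR^d\times\RR^d\times\Sph .
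\]
Both carry the topology of weak convergence, metrised by the bounded Lipschitz distance $\dist$. We write $|Q|$ for the total mass of $Q$, and $Q(\Delta)$ for its mass over a time interval $\Delta$. The energy of $\nu\in\Pcal$ is $\Ecal(\nu):=\frac12\int|v|^2\dd\nu$. The sets $\Pcal_e:=\{\Ecal\le e\}$ are compact.

In \eqref{e:gen}, each ordered pair $(i,j)$ collides with angle $\omega$ at rate $B(V_i-V_j,\omega)\,\dd\omega/(2N)$. The \emph{empirical flux} $Q^N\in\mathcal M$ gives mass $1/N$ to the point $(t,V_i(t-),V_j(t-),\omega)$ for each such collision. The pair $(\mu^N,Q^N)$ satisfies the balance equation
\begin{equation}\label{e:balance}
\int\varphi\,\dd\mu_t=\int\varphi\,\dd\mu_0+\int_{\Zcal}\mathbf 1_{\{t'\le t\}}\overline\nabla\varphi\;Q(\dd t',\dd v,\dd v_*,\dd\omega),\qquad t\in[0,T],\ \varphi\in C_b(\RR^d).
\end{equation}
This is an identity between finite measures, so it extends to bounded measurable $\varphi$. The mass action flux along a path $\mu$ is
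\[
\Lambda_\mu:=\tfrac12B(v-v_*,\omega)\,\dd t\,\mu_t(\dd v)\,\mu_t(\dd v_*)\,\dd\omega .
\]

\subsection{Assumptions}

\begin{assumption}[Kernel]\label{a:kernel}
There are $\gamma\in[0,2)$, $\alpha\in(0,1]$, $\kappa\ge1$ and $C<\infty$ such that for all arguments:
\begin{enumerate}[a)]
\item $B(z,\omega)\le C(1+|z|)^\gamma$;
\item $|B(z,\omega)-B(\tilde z,\tilde\omega)|\le C(1+|z|+|\tilde z|)^\kappa(|z-\tilde z|+|\omega-\tilde\omega|)^\alpha$;
\item $B(z,\omega)\ge C^{-1}(1+|z|)^{-\kappa}|z\cdot\omega|^\kappa$.
\end{enumerate}
\end{assumption}

Part c) lets the rate vanish, at polynomial speed, for grazing collisions and for equal velocities.

\begin{example}\label{ex:kernels}
Assumption~\ref{a:kernel} holds for $B\equiv1$. It also holds for $B(z,\omega)=|z|^\gamma\, \mathsf b(|z\cdot\omega|/|z|)$ with $0<\gamma<2$, if $\mathsf b$ is H\"older continuous on $[0,1]$ and bounded below by a positive multiple of a power. This includes hard spheres in every dimension $d\ge2$.
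\end{example}

\begin{assumption}[Initial condition]\label{a:init}
The configurations $V^N(0)$ are deterministic, $\mu^N_0\to\bar\mu$ in $\Pcal$, and $\Ecal(\mu^N_0)\to e<\infty$. Here $N$ may run through any increasing sequence of integers.
\end{assumption}

The inequality $\Ecal(\bar\mu)\le e$ may be strict, as in Example~\ref{ex:cold}. Collisions conserve energy, so $\mu^N_t\in\Pcal_{e+1}$ for all $t$ once $N$ is large. By Assumption~\ref{a:kernel}a), for $\nu\in\Pcal_{e+1}$ and $L\ge1$,
\begin{equation}\label{e:tail}
\iiint\mathbf 1_{\{|v|\vee|v_*|>L\}}B(v-v_*,\omega)\,\dd\omega\,\nu(\dd v)\nu(\dd v_*)\le CL^{\gamma-2}.
\end{equation}
Hence the total rate $\bar\lambda(\nu):=\frac12\iiint B\,\dd\omega\,\dd\nu\,\dd\nu$ is bounded and uniformly continuous on $\Pcal_{e+1}$.

\subsection{The large-deviation principle}

Let $\mathcal X:=D(0,T;\Pcal)\times\mathcal M$, with the Skorohod topology on the first factor. With $\ell(x):=x\log x-x+1$, set
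\[
\Hcal(Q|\Lambda):=\int\ell\Big(\frac{\dd Q}{\dd\Lambda}\Big)\dd\Lambda\quad\text{if }Q\ll\Lambda,\qquad \Hcal(Q|\Lambda):=\infty\quad\text{otherwise}.
\]
We call $(\mu,Q)\in\mathcal X$ \emph{balanced} if \eqref{e:balance} holds, $\sup_t\Ecal(\mu_t)<\infty$, and $\int v\,\dd\mu_t$ does not depend on $t$. Define
\begin{equation}\label{e:rate}
I^{\bar\mu,e}(\mu,Q):=\begin{cases}\Hcal(Q|\Lambda_\mu)&\text{if $(\mu,Q)$ is balanced, $\mu_0=\bar\mu$ and $\sup_t\Ecal(\mu_t)\le e$,}\\ \infty&\text{otherwise.}\end{cases}
\end{equation}

\begin{thm}\label{t:main}
Under Assumptions~\ref{a:kernel} and~\ref{a:init}, the pairs $(\mu^N,Q^N)$ satisfy the LDP in $\mathcal X$ with good rate function $I^{\bar\mu,e}$. That is, $I^{\bar\mu,e}$ has compact sublevel sets, and for every Borel set $A\subset\mathcal X$,
\[
-\inf_{A^\circ}I^{\bar\mu,e}\le\liminf_{N\to\infty}\frac1N\log\PP\big[(\mu^N,Q^N)\in A\big]\le\limsup_{N\to\infty}\frac1N\log\PP\big[(\mu^N,Q^N)\in A\big]\le-\inf_{\bar A}I^{\bar\mu,e}.
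\]
\end{thm}

\begin{remark}\label{r:contract}
The contraction principle gives the LDP for $\mu^N$ alone. It also gives the LDP when collisions are recorded by their unordered incoming and outgoing velocities, as in \cite{BBBC}. By Jensen's inequality, the rate is then \eqref{e:rate} with $Q$ and $\Lambda_\mu$ replaced by their images.
\end{remark}

Random initial conditions are covered as well.

\begin{cor}\label{c:random}
Let Assumption~\ref{a:kernel} hold. Let $V^N(0)$ be random, and suppose that $(\mu^N_0,\Ecal(\mu^N_0))$ satisfies the LDP in $\Pcal\times[0,\infty)$ with good rate function $I_0$. Then $(\mu^N,Q^N)$ satisfies the LDP with good rate function
\[
I(\mu,Q)=\inf_{e\ge0}\big\{I_0(\mu_0,e)+I^{\mu_0,e}(\mu,Q)\big\}.
\]
In particular, if the initial velocities are independent with Maxwellian law $\Max_\beta\propto\e^{-\beta|v|^2/2}\dd v$, then $I=\infty$ off the balanced pairs, and on them
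\begin{equation}\label{e:canonical}
I(\mu,Q)=\Hcal(\mu_0|\Max_\beta)+\beta\Big(\sup_{t\le T}\Ecal(\mu_t)-\Ecal(\mu_0)\Big)+\Hcal(Q|\Lambda_\mu).
\end{equation}
\end{cor}

The middle term in \eqref{e:canonical} is the exact correction to the rate function refuted in \cite{Hey}. For microcanonical data the energy is a constant $e$, and \cite{BBBC} proves an LDP for $\mu^N_0$ with a good rate function $H$. Corollary~\ref{c:random} then gives the full LDP with rate $H(\mu_0)+I^{\mu_0,e}(\mu,Q)$, which is the functional proposed there.

Since the LDP holds for all paths, the reversibility of the particle system passes to the rate function. Let $\mathsf S(\nu):=\int f\log f\,\dd v$ if $\nu=f\,\dd v$, and $\mathsf S(\nu):=\infty$ if $\nu$ has no density. Let $Q^\dagger$ be the image of $Q$ under $(t,v,v_*,\omega)\mapsto(t,v',v_*',\omega)$.

\begin{cor}\label{c:reverse}
Let Assumption~\ref{a:kernel} hold, and suppose that $B(v'-v_*',\omega)=B(v-v_*,\omega)$, as in Example~\ref{ex:kernels}. Then every balanced pair satisfies, in $(-\infty,\infty]$,
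\[
\mathsf S(\mu_0)+\Hcal(Q|\Lambda_\mu)=\mathsf S(\mu_T)+\Hcal(Q^\dagger|\Lambda_\mu).
\]
\end{cor}

For $Q=\Lambda_\mu$ this is Boltzmann's $H$-theorem as an equality. See \cite{Erbar} for a related chain rule obtained analytically, and \cite{GH} for the use of time reversal to derive such identities.

\section{Proof of the LDP lower bound}\label{s:lower}

The lower bound is a consequence of the following local estimate.

\begin{proposition}\label{p:lower}
Let Assumptions~\ref{a:kernel} and~\ref{a:init} hold, and let $I^{\bar\mu,e}(\mu,Q)<\infty$. For every $\delta>0$,
\[
\liminf_{N\to\infty}\frac1N\log\PP\Big[\sup_{t\le T}\dist(\mu^N_t,\mu_t)<\delta,\ \dist(Q^N,Q)<\delta\Big]\ge-\Hcal(Q|\Lambda_\mu).
\]
\end{proposition}

We fix such a pair and write $\Lambda:=\Lambda_\mu$ and $K:=\dd Q/\dd\Lambda$. The dynamics commutes with translations of all velocities, so we may assume that $\int v\,\dd\mu_t=0$. As $Q$ has no atoms in time, $t\mapsto\mu_t$ is continuous in total variation.

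The construction depends on one large integer $R$, and $N\to\infty$ is always taken first. Constants $C$ may depend on $d$, $T$, $B$, $e$ and $(\mu,Q)$, but not on $R$ or $N$. We write $o_R(1)$ for quantities that do not depend on $N$ and vanish as $R\to\infty$, and $o_N(1)$ for quantities that vanish as $N\to\infty$ at fixed $R$. All statements are meant for $R$ large, and for $N$ large depending on $R$.

In Section~\ref{s:approx} we extract a regular part of the flux and discretise it. In Section~\ref{s:ghost} we complete it to a finite schedule of collisions. In Section~\ref{s:jump} we bound the weight of the trajectories that follow this schedule, and Section~\ref{s:conclude} concludes the proof.

\subsection{Approximation of the rate functional}\label{s:approx}

Set
\[
J:=R^4,\quad h:=T/J,\quad s:=h/R,\quad\rho:=R^{-5},\quad\sigma:=R^{-(\kappa+2)/\alpha},\quad\eps:=\sigma R^{-6},\quad W:=1/\eps,\quad\eta:=\eps R^{-6}.
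\]
Let $t_k:=kh$ and $\Delta_k:=[t_k,t_{k+1}]$ for $0\le k<J$. By Assumption~\ref{a:kernel}b),
\begin{equation}\label{e:osc}
\text{$B$ changes by at most $CR^{-2}$ when its arguments move by $4\sigma$ within $\{|z|\le3R\}$.}
\end{equation}

Take a grid of half-open cubes of diameter $\eta$ whose boundaries are $\bar\mu$-null. Let $\Acal$ be the set of cubes that meet the closed ball of radius $W$. Choose points $x_a\in a$, with $x_a=0$ if $0\in a$. Let $\Ccal$ be a partition of $\Sph$ into at most $C\eta^{1-d}$ Borel sets $c$ of diameter at most $\eta$. Choose $\omega_c\in c$, and let $|c|$ be the measure of $c$. Finally set
\[
n:=\big(J\,(\#\Acal)^4\,\#\Ccal\big)^2,\qquad\xi:=n^{-2\kappa}.
\]
Note that $\#\Acal\ge W^4$. It is essential that \emph{all these parameters lie between $R^{-C}$ and $R^C$}.

The set of regular collisions, and the mass of the exceptional ones, are
\[
\Gcal:=\big\{(t,v,v_*,\omega):\ |v|\vee|v_*|\le R,\ B(v-v_*,\omega)\ge1/R,\ K\le R\big\},\qquad\delta_R:=Q(\Gcal^c).
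\]

\begin{lemma}\label{l:exc}
As $R\to\infty$, we have $\Lambda(\Gcal^c)\to0$ and $\delta_R\log R\to0$.
\end{lemma}

\begin{proof}
Let $\chi:=\min(1,2-\gamma)>0$. We have $\Lambda(B<1/R)\le T/R$ and $\Lambda(K>R)\le|Q|/R$. Together with \eqref{e:tail} this gives $\Lambda(\Gcal^c)\le CR^{-\chi}$. Young's inequality $LK\le\ell(K)+\e^L-1$ with $L=\frac\chi2\log R$ yields
\[
\frac\chi2\,\delta_R\log R\le\int_{\Gcal^c}\ell(K)\,\dd\Lambda+CR^{-\chi/2}.
\]
The right-hand side tends to zero because $\ell(K)$ is $\Lambda$-integrable.
\end{proof}

Let $m_k(a):=\min_{t\in\Delta_k}\mu_t(a)$. For $t\in\Delta_k$, $v\in a$ and $v_*\in b$ with $a,b\in\Acal$, put
\[
g:=\frac{m_k(a)}{\mu_t(a)}\,\frac{m_k(b)}{\mu_t(b)}\in[0,1],
\]
with $0/0:=0$. Define $\Lambda':=g\mathbf 1_\Gcal\Lambda\le\Lambda$ and $Q':=K\Lambda'\le Q$. A \emph{type} is a triple $\theta=(a,b,c)\in\Acal\times\Acal\times\Ccal$, which we identify with the set $a\times b\times c$. Set
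\[
q_k(\theta):=Q'(\Delta_k\times\theta),\qquad B_\theta:=B(x_a-x_b,\omega_c),\qquad\lambda_k(\theta):=\tfrac12h\,m_k(a)m_k(b)\,|c|\,B_\theta .
\]
Let $q_k(\theta,a',b')$ be the part of $q_k(\theta)$ for which $v'\in a'$ and $v_*'\in b'$. On $\Gcal$ the outgoing speeds are at most $2R\le W$, so these parts sum to $q_k(\theta)$ over $a',b'\in\Acal$. We round them by setting
\[
p_k(\theta,a',b'):=\lfloor n\,q_k(\theta,a',b')\rfloor,\qquad p_k(\theta):=\sum_{a',b'}p_k(\theta,a',b').
\]
By the choice of $n$, the total rounding error satisfies
\begin{equation}\label{e:round}
\sum_{k,\theta,a',b'}\big|q_k(\theta,a',b')-p_k(\theta,a',b')/n\big|\le n^{-1/2}.
\end{equation}

\begin{lemma}\label{l:regular}
The following hold.
\begin{enumerate}[(i)]
\item $|Q|-|Q'|\le\delta_R+C/R$.
\item If $q_k(\theta)>0$, then $|x_a|\vee|x_b|\le R+1$ and $1/(2R)\le B_\theta\le CR^2$.
\item $U_k(a):=\sum_{b,c}\big(p_k(a,b,c)+p_k(b,a,c)\big)\le Cn\,m_k(a)/R$.
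\item With the sum restricted to $p_k(\theta)>0$,
\[
\sum_{k,\theta}\frac{p_k(\theta)}n\Big(\log\frac{p_k(\theta)}{n\lambda_k(\theta)}-1\Big)\le\Hcal(Q|\Lambda)-|\Lambda|+o_R(1).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\sum_a|\overline\nabla\mathbf 1_a|\le4$, equation \eqref{e:balance} gives $\sum_a(\mu_t(a)-m_k(a))\le4Q(\Delta_k)$ for $t\in\Delta_k$. As $B\le CR^2$ on $\Gcal$, it follows that
\[
\int_\Gcal(1-g)\,\dd\Lambda\le CR^2h\sum_kQ(\Delta_k)\le CR^{-2}.
\]
Because $K\le R$ on $\Gcal$, this proves (i). With Lemma~\ref{l:exc} it also shows that $|\Lambda'|=|\Lambda|-o_R(1)$.

If $q_k(\theta)>0$, then $\Delta_k\times\theta$ meets $\Gcal$. By \eqref{e:osc}, this gives (ii) and $B\le(1+C/R)B_\theta$ on $\theta$. The definition of $g$ then implies
\begin{equation}\label{e:ref}
\Lambda'(\Delta_k\times\theta)\le(1+C/R)\lambda_k(\theta).
\end{equation}
In particular $q_k(\theta)\le2R\lambda_k(\theta)\le CR^3h\,m_k(a)m_k(b)|c|$. Summing over $b$ and $c$ gives (iii).

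For (iv), fix $(k,\theta)$ with $q:=q_k(\theta)>0$. Write $\lambda:=\lambda_k(\theta)\in(0,1]$ and $f(x):=x\log(x/\lambda)-x$. Jensen's inequality and \eqref{e:ref} give
\[
f(q)\le\int_{\Delta_k\times\theta}(K\log K-K)\,\dd\Lambda'+Cq/R .
\]
If $q=0$, the integral on the right vanishes. Since $K\log K-K=\ell(K)-1$ and $\ell\ge0$, the sum of all the $f(q)$ is at most $\Hcal(Q|\Lambda)-|\Lambda'|+C/R$. Finally, $x:=p_k(\theta)/n$ satisfies $0\le q-x\le(\#\Acal)^2/n$, so
\[
f(x)-f(q)=\int_x^q\log\frac\lambda y\,\dd y\le\int_0^{(\#\Acal)^2/n}\log\frac1y\,\dd y\le\frac{(\#\Acal)^2}n(1+\log n).
\]
These errors sum to at most $n^{-1/2}(1+\log n)=o_R(1)$.
\end{proof}

We also record that if $p_k(\theta,a',b')>0$, then
\begin{equation}\label{e:output}
|\Gamma_\omega(x_a,x_b)-(x_{a'},x_{b'})|\le C\eta R\qquad\text{for all }\omega\in c.
\end{equation}
Indeed, some collision in $\theta$ with speeds at most $R$ has its outcome in $a'\times b'$.

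\subsection{Construction of the ghost path}\label{s:ghost}

The next lemma replaces the escape sequences of \cite{AAPR}.

\begin{lemma}\label{l:control}
Consider two unordered lists of $m\ge2$ velocities with the same total momentum and the same total energy. One can be transformed into the other by at most $4m$ collisions.
\end{lemma}

\begin{proof}
A collision reflects the relative velocity and fixes the centre of mass. So one collision can move $(y_1,y_2)$ to any antipodal pair on the sphere with diameter $[y_1,y_2]$.

Work in the frame in which the total momentum is zero, and suppose that at least three entries are nonzero. As the entries sum to zero, two of them satisfy $y_1\cdot y_2<0$. Let $y_3$ be a third nonzero entry. The origin lies inside the sphere with diameter $[y_1,y_2]$. Since $d\ge2$, this sphere meets the hyperplane $y_3^\perp$, and one collision achieves $y_1\cdot y_3=0$. The origin now lies on the sphere with diameter $[y_1,y_3]$, and a second collision achieves $y_1=0$. The number of nonzero entries has decreased.

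After at most $2(m-2)$ collisions the list is $(w,-w,0,\dots,0)$, where $|w|$ is determined by the energy. Any two such lists differ by at most one collision. Each $\Gamma_\omega$ is an involution, so the reduction of the second list can be run backwards.
\end{proof}

The initial energy may sit at speeds that diverge with $N$. We first bring it down to speed $W$.

\begin{lemma}\label{l:cascade}
With probability at least $\e^{-CN/R}$, at most $CN/W^2$ collisions occur in $[0,s]$ and all speeds at time $s$ are at most $W$.
\end{lemma}

\begin{proof}
Call a particle slow if its speed is at most $L_0:=2\sqrt{e+1}$. At any time at least $N/2$ particles are slow. Let $|v|>W$, $|v_*|\le L_0$ and $z:=v-v_*$. The angles with $0.6|z|\le|z\cdot\omega|\le0.8|z|$ form a set of fixed positive measure. For these angles $B(z,\omega)\ge C^{-1}$ by Assumption~\ref{a:kernel}c), and both outgoing speeds are at most $L_0+0.8|z|\le0.9|v|$.

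Let $W_j:=(10/9)^jW$. We run stages $j=j_0,j_0-1,\dots,0$ in consecutive time slots of lengths $s_j:=2^{-j-1}s$, where $W_{j_0+1}$ exceeds all initial speeds. At the start of stage $j$ all speeds are at most $W_{j+1}$, and $P_j\le CN/W_j^2\le N/4$ particles have speed above $W_j$. We require that each of these collides exactly once, with its own slow partner and an angle as above, and that nothing else happens. Afterwards all speeds are at most $W_j$.

Each fast particle has at least $N/4$ available partners, and the total jump rate is at most $CN$. So stage $j$ has conditional probability at least $(s_j/C)^{P_j}\e^{-CNs_j}$. We allow no collision in the rest of $[0,s]$. The logarithm of the total probability is at least
\[
-CNs-CN\sum_{j\ge0}W_j^{-2}(j+\log R)\ge-CN/R,
\]
and the number of collisions is $\sum_jP_j\le CN/W^2$.
\end{proof}

Fix any configuration $V^N(s)$ that arises on the event of Lemma~\ref{l:cascade}. All estimates below are uniform in this choice.

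A \emph{ghost} is an unordered list of $n$ velocities, some of which are designated as \emph{bulk} entries. Each entry is attached to its own group of $M:=\lfloor N/n\rfloor$ particles. The remaining particles, fewer than $n$, will not collide after time $s$. We write $Y_i$ for the entry attached to particle $i$, and
\[
\Err:=\Big(\frac1N\sum_{i\text{ attached}}|V_i-Y_i|^2\Big)^{1/2}.
\]

The initial ghost $\hat y^0$ is defined as follows. If $N_a$ particles have velocity in $a\in\Acal$ at time $s$, form $\lfloor N_a/M\rfloor$ groups from them and attach each to a bulk entry $x_a$. Since $n\le N/M<n+1$, this produces between $n-\#\Acal$ and $n$ entries. Complete the list with zeros, attached to groups of left-over particles. Then
\begin{equation}\label{e:err0}
\Err\le(\eta^2+W^2\#\Acal/n)^{1/2}\le\eps/2\qquad\text{at time }s.
\end{equation}
In the special case $e=0$ we instead take all $n$ entries to be bulk entries equal to $0$. Then $\Err=o_N(1)$, so again $\Err\le\eps/2$.

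For $k=0,\dots,J-1$ we now define $y^k$ and $\hat y^{k+1}$ inductively.
\begin{itemize}
\item The ghost $y^k$ has $n_k(a):=\lfloor n(1-\rho)\mu_{t_k}(a)\rfloor$ bulk entries equal to $x_a$, for each $a\in\Acal$. Its other $r_k:=n-\sum_an_k(a)$ entries form the \emph{reservoir}. They are chosen so that $y^k$ has the same total momentum and energy as $\hat y^k$.
\item The ghost $\hat y^{k+1}$ is obtained from $y^k$ by selecting, for each $(\theta,a',b')$, exactly $p_k(\theta,a',b')$ pairs of bulk entries $(x_a,x_b)$, and replacing each by bulk entries $(x_{a'},x_{b'})$. All selected pairs are disjoint.
\end{itemize}

\begin{lemma}\label{l:ghost}
This construction is possible, and it has the following properties.
\begin{enumerate}[(i)]
\item If $U_k(a)>0$, then $n_k(a)-U_k(a)\ge(1-C/R)\,n\,m_k(a)$.
\item Each ghost has total energy at most $(e+1)n$.
\item The ghost $y^k$ is obtained from $\hat y^k$ by at most $4D_k$ collisions among $D_k$ entries, where $D_k\ge r_k$ and $\sum_kD_k\le Cn(\delta_R+1/R)$.
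\end{enumerate}
\end{lemma}

\begin{proof}
If $U_k(a)\ge1$, Lemma~\ref{l:regular}(iii) gives $1\le U_k(a)\le Cn\,m_k(a)/R$. Since $n_k(a)\ge n(1-\rho)m_k(a)-1$, we obtain (i). In particular, the disjoint pairs can be selected.

We next construct the reservoirs. If $e=0$, then $\mu_t=\delta_0$ and all ghosts can be taken to consist of zeros. So let $e>0$. By \eqref{e:err0}, the momentum and energy per entry of $\hat y^0$ are within $C\eps$ of $0$ and $e$. By \eqref{e:output}, each replacement changes the total momentum and energy by at most $C\eta R^2\le C\eps$. There are at most $n|Q|$ replacements in all. Hence the momentum and energy per entry stay within $C\eps$ of $0$ and $e$ throughout the induction, which gives (ii).

Since $\mu_{t_k}$ has mean zero and energy at most $e$, the bulk of $y^k$ has total energy at most $n((1-\rho)e+C\eta)$. Its total momentum has norm at most
\[
n\eta+2ne/W+(W+1)\#\Acal\le C\eps n .
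\]
So the reservoir must have a prescribed momentum $\Pi$ with $|\Pi|\le C\eps n$, and a prescribed energy $E\ge n(\rho e-C\eps)$. As $r_k\ge\rho n$ and $\eps/\rho\to0$, we have $2E\ge|\Pi|^2/r_k$. We may therefore put all reservoir entries at $\Pi/r_k$, and then add suitable vectors $w$ and $-w$ to two of them.

For (iii), let $\hat n_k(a)$ be the number of bulk entries of $\hat y^k$ equal to $x_a$. Leave $\min(n_k(a),\hat n_k(a))$ of them untouched. The other entries of $\hat y^k$, and likewise of $y^k$, number
\[
D_k:=r_k+\sum_a(n_k(a)-\hat n_k(a))_+ .
\]
These two sublists have the same momentum and energy, so Lemma~\ref{l:control} applies to them.

It remains to bound the $D_k$. First, $r_k\le n(\rho+2e/W^2)+\#\Acal$, so $\sum_kr_k\le Cn/R$. Second, $\mu^N_0(a)\to\bar\mu(a)$ for each $a$, and few particles have collided by time $s$. Therefore
\[
\sum_a(n_0(a)-\hat n_0(a))_+\le n\big(C/W^2+o_N(1)\big)+\#\Acal\le Cn/R .
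\]
Third, up to rounding errors, \eqref{e:balance} and the definition of $\hat y^{k+1}$ give
\[
n_{k+1}(a)-n_k(a)=n(1-\rho)\int_{\Delta_k}\overline\nabla\mathbf 1_a\,\dd Q,\qquad\hat n_{k+1}(a)-n_k(a)=n\int_{\Delta_k}\overline\nabla\mathbf 1_a\,\dd Q' .
\]
By \eqref{e:round}, the rounding errors sum over $k$ and $a$ to at most $C\sqrt n$. Thus
\[
\sum_{k\ge1}\sum_a|n_k(a)-\hat n_k(a)|\le4n(|Q|-|Q'|)+4n\rho|Q|+C\sqrt n,
\]
and Lemma~\ref{l:regular}(i) completes the proof.
\end{proof}

\subsection{Jump bounds}\label{s:jump}

The schedule may ask for a collision whose true rate is tiny or zero. To allow for this we enlarge the process on $[s,T]$. Each ordered pair also undergoes \emph{idle} events, with angle $\omega$, at rate $\xi\,\dd\omega/(2N)$. Idle events change no velocity and are not counted in $Q^N$, so the law of $(\mu^N,Q^N)$ is unchanged.

A \emph{history} is the finite sequence of all events in $[s,T]$. Each event consists of a time, an ordered pair, an angle, and a mark saying whether it is a collision or idle. As reference measure we take Lebesgue measure on ordered times, counting measure on pairs and marks, and $\dd\omega$ on angles. Given $V^N(s)$, the history has density
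\begin{equation}\label{e:density}
\Big(\prod_{\text{events}}\frac{\mathsf r}{2N}\Big)\exp\Big(-\int_s^T\Theta_t\,\dd t\Big),\qquad\Theta_t\le N\big(\bar\lambda(\mu^N_t)+\xi\big).
\end{equation}
Here $\Theta_t$ is the total rate of events, $\mathsf r=B(V_i-V_j,\omega)$ for a collision, and $\mathsf r=\xi$ for an idle event. The \emph{weight} of a set of histories is the integral over it of the product in \eqref{e:density}, without the exponential factor.

We now define the \emph{admissible} histories. In these, an event is a collision if $B(V_i-V_j,\omega)\ge\xi$, and it is idle otherwise. Thus always $\mathsf r=\max(B,\xi)$. Events occur only in the following \emph{rounds}, and no particle takes part twice in the same round.
\begin{itemize}
\item \emph{Repair rounds.} Divide $[t_k+s,t_k+2s]$ into $4n$ equal slots, and assign one slot to each collision of Lemma~\ref{l:ghost}(iii), in order. Suppose that such a collision involves two given entries and the angle $\bar\omega$. The two attached groups are matched in any way. Each of the $M$ resulting pairs has one event, at any time in the slot and with any angle $\omega$ such that $|\omega-\bar\omega|\le n^{-2}$. At this event $(Y_i,Y_j)$ is replaced by $\Gamma_{\bar\omega}(Y_i,Y_j)$.
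\item \emph{Regular rounds.} In $[t_k+2s,t_{k+1}]$ there are exactly $Mp_k(\theta)$ events of each type $\theta=(a,b,c)$. For such an event, the first particle is any particle attached to a bulk entry $x_a$ of $y^k$, the second is any particle attached to a bulk entry $x_b$, and $\omega\in c$. At $Mp_k(\theta,a',b')$ of these events, selected by a fixed rule, $(Y_i,Y_j)$ is replaced by $(x_{a'},x_{b'})$. At the end of the round the particles are regrouped according to their values $Y_i$, so that they are attached to the entries of $\hat y^{k+1}$.
\end{itemize}
There are $J$ regular rounds, and at most $4\sum_kD_k\le n$ repair rounds.

\begin{lemma}\label{l:track}
Along every admissible history, $\Err\le\eps$ at all times in $[s,T]$.
\end{lemma}

\begin{proof}
Consider an event, and let $\mathbf V=(V_i,V_j)$ and $\mathbf Y=(Y_i,Y_j)$ become $\mathbf V'$ and $\mathbf Y'$. By linearity,
\[
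\mathbf V'-\mathbf Y'=\Gamma_\omega(\mathbf V-\mathbf Y)+(\Gamma_\omega\mathbf Y-\mathbf Y')+(\mathbf V'-\Gamma_\omega\mathbf V).
\]
The first term has the same norm as $\mathbf V-\mathbf Y$. The second has norm at most $C\eta R$ in a regular round, by \eqref{e:output}, and at most $Cn^{-2}|\mathbf Y|$ in a repair round. The third vanishes for a collision. For an idle event it has norm $\sqrt2\,|z\cdot\omega|$ with $z=V_i-V_j$. Since $B(z,\omega)<\xi$, Assumption~\ref{a:kernel}c) bounds this by $Cn^{-2}(1+|z|)$.

The pairs in a round are disjoint, and both the particles and the ghost have bounded energy per particle. By Minkowski's inequality, a regular round or any initial part of it increases $\Err$ by at most $C(\eta R+n^{-2})$. For a repair round the bound is $Cn^{-2}$. With \eqref{e:err0} we obtain
\[
\Err\le\eps/2+CJ\eta R+C(J+n)n^{-2}\le\eps .\qedhere
\]
\end{proof}

Call an event in a regular round \emph{accurate} if both of its particles satisfy $|V_i-Y_i|\le\sigma$ at the start of the round. By Lemma~\ref{l:track}, each regular round contains at most $N\eps^2/\sigma^2=NR^{-12}$ inaccurate events. By \eqref{e:osc} and Lemma~\ref{l:regular}(ii), an accurate event of type $\theta$ is a collision and has $\mathsf r\ge(1-C/R)B_\theta$. An inaccurate one still has $\mathsf r\ge\xi\ge R^{-C}B_\theta$.

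\begin{lemma}\label{l:weight}
The weight $\mathsf w$ of the admissible histories satisfies
\[
\frac1N\log\mathsf w\ge-\Hcal(Q|\Lambda)+|\Lambda|-o_R(1)-o_N(1).
\]
\end{lemma}

\begin{proof}
We bound the weight of each round uniformly in the admissible past, and then multiply.

In a repair round there are $M!$ matchings. The time of each event ranges over a slot of length $s/(4n)$, its angle ranges over a set of measure at least $C^{-1}n^{-2(d-1)}$, and $\mathsf r\ge\xi$. Since $M!\ge(M/\e)^M$ and $M/N\ge1/(2n)$, the weight of the round is at least
\[
M!\Big(\frac{s}{4n}\cdot\frac{1}{Cn^{2(d-1)}}\cdot\frac\xi{2N}\Big)^M\ge R^{-CM}.
\]
By Lemmas~\ref{l:ghost}(iii) and~\ref{l:exc}, all repair rounds together contribute at least $-C(\delta_R+1/R)\log R=-o_R(1)$ to $N^{-1}\log\mathsf w$.

Consider the $k$th regular round, and write $P_\theta:=Mp_k(\theta)$ and $P:=\sum_\theta P_\theta$. The ordered times have volume $(h-2s)^P/P!$. There are $P!/\prod_\theta P_\theta!$ sequences of types. For each sequence, the angles have measure $\prod_\theta|c|^{P_\theta}$. By Lemma~\ref{l:ghost}(i), whenever a particle attached to $x_a$ is needed, at least $(1-C/R)nM\,m_k(a)$ unused ones are available. Using the bounds on $\mathsf r$ above and the definition of $\lambda_k(\theta)$, the weight of the round is at least
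\[
R^{-CNR^{-12}}\prod_\theta\frac1{P_\theta!}\Big((1-C/R)\,\frac{(nM)^2}N\,\lambda_k(\theta)\Big)^{P_\theta}.
\]
The number of types does not depend on $N$, and $nM/N\to1$. By Stirling's formula, $N^{-1}$ times the logarithm of this expression is at least
\[
-\sum_\theta\frac{p_k(\theta)}n\Big(\log\frac{p_k(\theta)}{n\lambda_k(\theta)}-1\Big)-\frac CR\,Q(\Delta_k)-CR^{-12}\log R-o_N(1).
\]
Sum over the $J=R^4$ regular rounds and apply Lemma~\ref{l:regular}(iv).
\end{proof}

\subsection{Proof of the lower bound in path space}\label{s:conclude}

\begin{proof}[Proof of Proposition~\ref{p:lower}]
Suppose that the event of Lemma~\ref{l:cascade} occurs and is followed by an admissible history. We first show that
\begin{equation}\label{e:close}
\sup_{t\le T}\dist(\mu^N_t,\mu_t)+\dist(Q^N,Q)\le o_R(1)+o_N(1).
\end{equation}
Note that $\max_kQ(\Delta_k)=o_R(1)$, and that $\dist(\mu_t,\mu_{t_k})\le4Q(\Delta_k)$ for $t\in\Delta_k$.

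For $t\le s$ we have $\dist(\mu^N_t,\bar\mu)\le C/W^2+o_N(1)$. For $t\in\Delta_k$ with $t\ge s$, Lemma~\ref{l:track} shows that $\mu^N_t$ is within $C\eps+o_N(1)$ of the empirical measure of the $Y_i$. That measure is within $C(D_k/n+Q(\Delta_k))$ of the empirical measure of $y^k$, which in turn is within $\eta+Cr_k/n$ of $\mu_{t_k}$. By Lemma~\ref{l:ghost}(iii), this proves the first half of \eqref{e:close}.

The collisions before time $s$, the repair events and the inaccurate events number at most $CN(\delta_R+1/R)$ in total. Every other event belongs to some regular round $k$ and has some type $\theta$. It contributes an atom of $Q^N$ within distance $C\sigma$ of the set $\Delta_k\times\theta$, whose diameter is at most $h+C\eta$. Round $k$ has $Mp_k(\theta)$ events of type $\theta$. Thus \eqref{e:round} and Lemma~\ref{l:regular}(i) give the second half of \eqref{e:close}.

Since $\bar\lambda$ is uniformly continuous on $\Pcal_{e+1}$, it follows from \eqref{e:density} and \eqref{e:close} that
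\[
\frac1N\int_s^T\Theta_t\,\dd t\le\int_0^T\bar\lambda(\mu_t)\,\dd t+o_R(1)+o_N(1)=|\Lambda|+o_R(1)+o_N(1).
\]
By Lemma~\ref{l:weight}, the conditional probability of an admissible history, given $V^N(s)$, is therefore at least $\exp(-N[\Hcal(Q|\Lambda)+o_R(1)+o_N(1)])$. The Markov property at time $s$ and Lemma~\ref{l:cascade} give the same bound, with a new $o_R(1)$, for the probability of \eqref{e:close}. Let $N\to\infty$ and then $R\to\infty$.
\end{proof}

\section{LDP upper bound}\label{s:upper}

The upper bound follows the standard exponential martingale argument, as in \cite{Leonard,Hey,BBBC}. We include it because our initial conditions and kernels differ from those treated there.

\begin{proposition}\label{p:tight}
The laws of $(\mu^N,Q^N)$ are exponentially tight in $\mathcal X$.
\end{proposition}

\begin{proof}
The total collision rate is at most $CN$. So for a time interval $\Delta$, the count $NQ^N(\Delta)$ is dominated by a Poisson variable of mean $CN|\Delta|$. By \eqref{e:tail}, the count $NQ^N(|v|\vee|v_*|>L)$ is dominated by one of mean $CNL^{\gamma-2}$. A Poisson variable of mean $Nx$ exceeds $Ny\ge Nx$ with probability at most $(\e x/y)^{Ny}$.

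Given $A>0$, we can therefore choose $L_0,L_1,\dots$ such that
\[
\PP\big[|Q^N|>L_0\big]\le\e^{-AN},\qquad\PP\big[Q^N(|v|\vee|v_*|>L_j)>1/j\big]\le\e^{-(A+j)N}\quad(j\ge1).
\]
By Prokhorov's theorem, $Q^N$ is exponentially tight. The path $\mu^N$ takes values in the compact set $\Pcal_{e+1}$, and $\dist(\mu^N_t,\mu^N_{t'})\le4Q^N([t,t'])$. The Poisson bound gives, for each $y>0$,
\[
\lim_{\tau\to0}\limsup_{N\to\infty}\frac1N\log\PP\Big[\sup_{|t-t'|\le\tau}\dist(\mu^N_t,\mu^N_{t'})>y\Big]=-\infty .
\]
This implies exponential tightness of $\mu^N$ in the Skorohod space \cite[Chapter~4]{FK}.
\end{proof}

\begin{proposition}\label{p:upper}
For every $(\mu,Q)\in\mathcal X$, with the infimum taken over its open neighbourhoods $O$,
\[
\inf_O\ \limsup_{N\to\infty}\frac1N\log\PP\big[(\mu^N,Q^N)\in O\big]\le-I^{\bar\mu,e}(\mu,Q).
\]
\end{proposition}

\begin{proof}
We may assume that $(\mu,Q)$ is a limit of realisations of $(\mu^N,Q^N)$ along a subsequence. Otherwise some neighbourhood has probability zero for all large $N$. Then $\mu_0=\bar\mu$. Moreover $\Ecal(\mu_t)\le e$ for all $t$ by lower semicontinuity, and the momentum of $\mu_t$ is constant by uniform integrability.

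For $f\in C_b(\Zcal)$, the exponential martingale of the collision process gives
\[
\mathbb E\exp\Big(N\int f\,\dd Q^N-N\int(\e^f-1)\,\dd\Lambda_{\mu^N}\Big)\le\e^{C_f},
\]
where $C_f$ accounts for the diagonal terms $i=j$ and does not depend on $N$. By \eqref{e:tail} and dominated convergence, the functional $\int f\,\dd Q-\int(\e^f-1)\,\dd\Lambda_\mu$ is continuous on $D(0,T;\Pcal_{e+1})\times\mathcal M$. Its supremum over $f$ is $\Hcal(Q|\Lambda_\mu)$. Markov's inequality therefore bounds the left-hand side in the proposition by $-\Hcal(Q|\Lambda_\mu)$.

If this entropy is infinite, we are done. If it is finite, then $Q$ has no atoms in time. So \eqref{e:balance} passes to the limit at $T$ and at the continuity points of $\mu$, and then holds everywhere by right continuity. In that case $I^{\bar\mu,e}(\mu,Q)=\Hcal(Q|\Lambda_\mu)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
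Propositions~\ref{p:lower} and~\ref{p:upper} give matching local bounds at every point of $\mathcal X$. Hence $I^{\bar\mu,e}$ is lower semicontinuous and the weak LDP holds \cite[Theorem~4.1.11]{DZ}. By Proposition~\ref{p:tight} and \cite[Lemma~1.2.18]{DZ}, the full LDP holds and the rate function is good.
\end{proof}

\section{Random initial conditions and time reversal}\label{s:random}

\begin{proof}[Proof of Corollary~\ref{c:random}]
We use the usual argument for mixtures, see \cite{Biggins}. Fix $(\bar\mu,e)$ and an open or closed subset of $\mathcal X$. Theorem~\ref{t:main} holds along every sequence satisfying Assumption~\ref{a:init}. By a diagonal argument, its bound for this set holds, up to an arbitrarily small error, uniformly over all initial configurations whose empirical measure and energy lie in a small enough neighbourhood of $(\bar\mu,e)$.

Conditioning on $V^N(0)$ thus gives matching local bounds for the triple $(\mu^N,Q^N,\Ecal(\mu^N_0))$, with rate $I_0(\mu_0,e)+I^{\mu_0,e}(\mu,Q)$. The energy is exponentially tight, and the estimates in Proposition~\ref{p:tight} depend only on an upper bound for it. So the triple satisfies the full LDP with a good rate function, and the contraction principle gives the first claim.

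For Maxwellian data, the LDP for the initial condition holds with
\[
I_0(\nu,e)=\Hcal(\nu|\Max_\beta)+\beta(e-\Ecal(\nu))\quad\text{if }\Ecal(\nu)\le e,
\]
and $I_0=\infty$ otherwise. This is known (see \cite{BBBC}), and we recall the reason. Apply the exponential Markov inequality to the test functions $\varphi+\beta'|v|^2/2$, with $\varphi\in C_b(\RR^d)$ and $\beta'<\beta$. This gives exponential tightness, and the local upper bound with rate $\Hcal(\nu|\Max_\beta)+\sup_{\beta'<\beta}\beta'(e-\Ecal(\nu))$. For the lower bound, change the law of $N-1$ velocities to $\nu$, and let the last particle have energy $N(e-\Ecal(\nu))+O(1)$. The infimum over $e$ in the corollary is attained at $e=\sup_t\Ecal(\mu_t)$, which gives \eqref{e:canonical}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:reverse}]
If $Q$ has an atom in time, both sides are infinite. Otherwise $\mu$ is continuous, and we use Maxwellian initial data.

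Each $\Gamma_\omega$ is an involution that preserves $\Max_\beta\otimes\Max_\beta$ and $B$. So the law of $(\mu^N,Q^N)$ is invariant under the map that reverses time and replaces $Q$ by $Q^\dagger$. This map is a homeomorphism of the closed subset of $\mathcal X$ on which $\mu$ has no jump at $T$. By uniqueness of the rate function, \eqref{e:canonical} is invariant under it. Now use
\[
\Hcal(\nu|\Max_\beta)-\beta\Ecal(\nu)=\mathsf S(\nu)+\tfrac d2\log(2\pi/\beta),
\]
and cancel the common term $\beta\sup_t\Ecal(\mu_t)$.
\end{proof}

\section{Optimality of the growth condition}\label{s:opt}

The energy that is not visible in $\mu_t$ does not contribute to the cost \eqref{e:rate}, because the fast particles that carry it have total collision rate $o(N)$. This is no longer true when the kernel grows quadratically.

\begin{proposition}
The kernel $B(z,\omega)=|z|^2$ satisfies Assumption~\ref{a:kernel} with $\gamma=2$, and the conclusion of Theorem~\ref{t:main} fails for it.
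\end{proposition}

\begin{proof}
The three inequalities hold with $\gamma=\kappa=2$ and $\alpha=1$. Take the initial condition of Example~\ref{ex:cold} with $e>0$. The constant path $\mu_t=\delta_0$ with $Q=0$ has $I^{\delta_0,e}(\mu,Q)=0$. On the other hand, with $\bar V:=N^{-1}\sum_iV_i$, the total collision rate is
\[
\frac1{2N}\sum_{i,j}|V_i-V_j|^2=\sum_i|V_i-\bar V|^2=N(2e+o(1)),
\]
and it is conserved. So $N|Q^N|$ is a Poisson variable, and
\[
\lim_{\delta\to0}\lim_{N\to\infty}\frac1N\log\PP\big[|Q^N|<\delta\big]=-2eT<0 .
\]
This contradicts the lower bound.
\end{proof}

\section{List of symbols}\label{s:symbols}

\begin{center}
\begin{tabular}{lll}
$B,\ \Gamma_\omega$ & collision kernel and collision map & Eqn.~\eqref{e:gen}\\
$\mu^N,\ Q^N$ & empirical measure and flux & Secs.~1, \ref{s:results}\\
$\Lambda_\mu,\ \bar\lambda,\ \Ecal$ & mass action flux, total rate, energy & Sec.~\ref{s:results}\\
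$\bar\mu,\ e$ & limiting initial measure and energy & Ass.~\ref{a:init}\\
$\Hcal,\ I^{\bar\mu,e}$ & relative entropy and rate function & Eqn.~\eqref{e:rate}\\
$R,\ \Gcal,\ \delta_R$ & cutoff, regular collisions, exceptional mass & Sec.~\ref{s:approx}\\
$J,\ h,\ s$ & number of steps, step length, repair time & Sec.~\ref{s:approx}\\
$\Acal,\ \Ccal,\ \eta,\ W$ & velocity and angle cells, mesh, velocity range & Sec.~\ref{s:approx}\\
$q_k,\ p_k,\ \lambda_k$ & discretised flux, its rounding, reference flux & Sec.~\ref{s:approx}\\
$y^k,\ \hat y^k,\ n,\ M$ & ghosts, their length, group size & Sec.~\ref{s:ghost}\\
$\rho,\ r_k,\ D_k$ & reservoir fraction and size, repaired entries & Sec.~\ref{s:ghost}\\
$\eps,\ \sigma,\ \xi$ & mean-square and individual accuracy, idle rate & Sec.~\ref{s:jump}
\end{tabular}
\end{center}

\end{document}
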